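\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathbb R}
\newcommand{\Cm}{\mathbb C}
\newcommand{\Tm}{\mathbb T}
\newcommand{\Sm}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sfn}{\mathsf n}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfu}{\mathsf u}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
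\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{The random Schr\"odinger equation at weak coupling:\\
Open channels and the bimodal law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the scattering of Schr\"odinger waves of a fixed energy by a slab filled with a
time-independent Gaussian potential of strength $\eps\ll1$, in dimensions two and three.
The slab has thickness $\tau\eps^{-2}$ and does not absorb. We prove that, for every
$\tau>0$, the empirical distribution of the transmission eigenvalues has a deterministic
limit as $\eps\to0$. This limit is determined by a nonlinear extension of the radiative
transport equation. For $\tau\ge1$, the limiting fraction of the eigenvalues in $[1-h,1]$
is of the order $\sqrt h/\tau$. Thus, however opaque the slab is on average, some incident
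waves cross it with a vanishing loss. As $\tau\to\infty$, the limit becomes Dorokhov's
bimodal law, whose density is proportional to $1/(T\sqrt{1-T})$ for all admissible
correlation functions. Ohm's law and the one-third suppression of the shot noise follow.
The proof reduces the problem to the average Green's function of a two-component equation,
and needs no diagram expansions.
\end{abstract}

\section{Introduction}

We study the passage of waves through a thick layer of a weakly random medium, modeled by
the Schr\"odinger equation
\begin{equation}\label{schr}
i\frac{\partial\psi}{\partial t}+\frac12\Delta\psi-\eps\one_D(x)V(x)\psi=0,
\qquad x=(z,y)\in\cC=\Rm\times\Tm,
\end{equation}
in dimension $d=2$ or $d=3$. The cross-section $\Tm=\Rm^{d-1}/W\mathbb Z^{d-1}$ is a large
torus, and $V$ is a real centered stationary Gaussian field on $\cC$. Its covariance is the
periodization of a fixed even function $R$ on $\Rm^d$:
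\[
\E[V(x')V(x'+x)]=R_W(x):=\sum_{n\in\mathbb Z^{d-1}}R(z,y+Wn).
\]
Scattering becomes appreciable over distances of the order $L=\eps^{-2}$, and the medium
fills the slab
\[
D=[z_0,z_1]\times\Tm,\qquad z_0=0,\quad z_1=\tau L.
\]

A solution $\psi=e^{-it/2}u(x)$ of unit wave number satisfies
\begin{equation}\label{helm}
(P+q)u=0,\qquad P=-\Delta-1,\qquad q=2\eps\one_DV.
\end{equation}
We expand it in the transverse modes
\[
u_k(z)=W^{-(d-1)/2}\int_\Tm e^{-ik\cdot y}u(z,y)\,dy,\qquad k\in(2\pi/W)\mathbb Z^{d-1}.
\]
The modes with $|k|<1$ propagate, and we denote their number by $N$. If $u$ is bounded, then
to the left ($j=0$) and to the right ($j=1$) of the slab the modes with $|k|>1$ decay, while
\begin{equation}\label{ampl}
u_k(z)=\frac{a_{j,k}\,e^{-i\beta_k|z-z_j|}+b_{j,k}\,e^{i\beta_k|z-z_j|}}{\sqrt{2\beta_k}},
\qquad\beta_k=\sqrt{1-|k|^2},\quad|k|<1.
\end{equation}
By the Fredholm alternative, the incoming amplitudes $a_0,a_1\in\Cm^N$ may be prescribed at
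will. Conservation of the flux shows that they determine the outgoing ones, and that the
matrix in
\begin{equation}\label{smatrix}
\begin{pmatrix}b_0\\ b_1\end{pmatrix}
=\begin{pmatrix}\fr&\ft'\\ \ft&\fr'\end{pmatrix}\begin{pmatrix}a_0\\ a_1\end{pmatrix}
\end{equation}
is unitary. The eigenvalues $1\ge T_1\ge\dots\ge T_N\ge0$ of $\ft\ft^*$ are the
\emph{transmission eigenvalues}. The largest one is the greatest fraction of the incident
flux that can be sent through the slab. Their sum is the Landauer conductance, and
$\sum T_n(1-T_n)$ is the shot noise power.

\subsubsection*{The kinetic regime}

Most of what is known about the weak coupling limit concerns the low moments of a wave that
is prepared independently of the medium. Chen, Komorowski and Ryzhik~\cite{CKR} computed
the first moment in $\Rm^d$, for small kinetic times, and found that the average wave
function is damped exponentially. The second moments obey a linear Boltzmann equation. This
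was proved by Spohn~\cite{Spohn} for small kinetic times, and by Erd\H os and
Yau~\cite{EY} for all kinetic times. In our geometry, the stationary form of that equation is
\begin{equation}\label{rte}
\mu\frac{\partial f}{\partial Z}=\cL f:=\int_\Sm\sigma(\omega,\omega')
\big(f(Z,\omega')-f(Z,\omega)\big)\,d\omega',
\qquad\sigma(\omega,\omega')=\frac{\hat R(\omega-\omega')}{(2\pi)^{d-1}}.
\end{equation}
Here $Z=z/L$, the direction $\omega$ lies on the unit sphere $\Sm\subset\Rm^d$,
$\mu=\omega_1$, and $\hat R(p)=\int e^{-ip\cdot x}R(x)dx$. Diffusion on longer time scales
was established in~\cite{ESY,Hernandez,BDH}. For the lattice model at weak disorder, the
preprint~\cite{OpenAI} obtains absolutely continuous spectrum in $d\ge3$.

Equation (\ref{rte}) predicts that the mean of the $T_n$ is of the order $1/\tau$ in a thick
slab. It does not say how the transmission is shared among the channels. For that, one needs
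all the traces $\Tr(\ft\ft^*)^n$, which involve moments of the wave of every order.

\subsubsection*{The bimodal law}

One might expect every $T_n$ to be small in a thick slab. Dorokhov~\cite{Dorokhov} predicted
in 1984 that the $T_n$ have instead a density proportional to $1/(T\sqrt{1-T})$. Most
channels are then nearly closed, and the current is carried by a fraction $O(1/\tau)$ of
open ones. One consequence is that the shot noise of a diffusive conductor is one third of
its Poisson value~\cite{BB}. Another is that a suitably shaped wave passes through an opaque
layer, which is the basis of the experiment~\cite{VM}. We refer to~\cite{Beenakker} for a
review.

There are two physical derivations. The first, due to Dorokhov and to Mello, Pereyra and
Kumar~\cite{MPK}, replaces the potential by an ensemble of transfer matrices in which all the
modes are equivalent. The second, due to Nazarov~\cite{Nazarov}, applies the quasiclassical
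approximation to a $2\times2$ matrix Green's function. Gaspard and Goetschy (see~\cite{GG})
have extended the second approach beyond the diffusive regime. They arrive formally at a
matrix transport equation of the type introduced by Eilenberger~\cite{Eilenberger}.

The closest rigorous results concern the Anderson model on a strip, with the number of modes
kept fixed as the coupling vanishes. The transfer matrix then converges to a matrix
diffusion~\cite{BDR,VV}. Bachmann, Butz and De Roeck~\cite{BBDR} obtain in a further scaling
limit an ensemble close to that of~\cite{MPK}, and prove Ohm's law for the latter. To our
knowledge, neither the bimodal law nor the existence of open channels has been derived from
the Schr\"odinger equation in a wide sample.

\subsection*{The main results}

We derive both from (\ref{helm}), at a fixed energy. We first find the limit distribution
of the $T_n$ for an arbitrary $\tau$, and then study it near $T=1$ and for large $\tau$.

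\subsubsection*{The correlation function}

We assume that, for some $m>d$,
\begin{equation}\label{assume}
|R(x)|\le\frac{C}{(1+|x|)^{m}},\qquad 0\le\hat R(p)\le\frac{C}{(1+|p|)^{d+1}},
\qquad\hat R(p)>0\ \hbox{ for }|p|\le2.
\end{equation}
The last condition means that $\sigma$ is bounded from below on $\Sm\times\Sm$. No isotropy
is needed. The integrable correlation functions of the Schoenberg class used in~\cite{CKR}
all satisfy~(\ref{assume}). The width $W$ depends on $\eps$. We require that
\begin{equation}\label{width}
L\le W\le L^{A_0}
\end{equation}
for some fixed $A_0$, and that no mode has exactly $|k|=1$. Thus $N$ is of the order
$W^{d-1}$.

\subsubsection*{A slab of finite thickness: a nonlinear transport equation}

Given a function $\alpha(Z,\omega)$, we write
\[
\check\alpha(Z,\omega)=\alpha(Z,-\omega),\qquad
\theta=\frac{\alpha+\check\alpha}2,\qquad\delta=\frac{\alpha-\check\alpha}2 .
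\]
A prime on these functions means that they are evaluated at $(Z,\omega')$. For an angle
$\varphi\in(0,\pi/2)$, consider the boundary value problem
\begin{gather}
\mu\frac{\partial\alpha}{\partial Z}=\int_\Sm\sigma(\omega,\omega')\,
\frac{\sin\delta'+\sin(\theta'-\alpha)}{\cos\delta'}\,d\omega',\qquad0<Z<\tau,\label{nt}\\
\alpha(0,\omega)=\varphi\ \hbox{ for }\mu>0,\qquad
\alpha(\tau,\omega)=-\varphi\ \hbox{ for }\mu<0.\label{bc}
\end{gather}
By a solution we always mean a function that is continuous on $[0,\tau]\times\{\mu\ne0\}$,
is $C^1$ in $Z$, and satisfies $|\alpha|\le\varphi$. The linearization of (\ref{nt}) at
$\alpha=0$ is (\ref{rte}). The current of a solution is
\begin{equation}\label{current}
\cJ=\frac{\int_\Sm\mu\tan\delta(Z,\omega)\,d\omega}{\int_\Sm|\mu|\,d\omega},
\end{equation}
and we will see that it does not depend on $Z$. Finally, set
\[
f_\varphi(T)=\frac{T\sin\varphi\cos\varphi}{1-T\sin^2\varphi}.
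\]

\begin{theorem}\label{thm-limit}
Let $d\in\{2,3\}$, and assume \eqref{assume} and \eqref{width}. For every $\tau>0$ there is
a probability measure $\nu_\tau$ on $[0,1]$, which depends only on $\tau$ and $\sigma$,
such that
\begin{equation}\label{limit}
\lim_{\eps\to0}\E\Big|\frac1N\sum_{n=1}^Nf(T_n)-\int f\,d\nu_\tau\Big|=0
\qquad\hbox{for all }f\in C[0,1].
\end{equation}
For every $\varphi\in(0,\pi/2)$, problem \eqref{nt}--\eqref{bc} has a solution whose
current satisfies
\begin{equation}\label{transform}
\int f_\varphi\,d\nu_\tau=\cJ.
\end{equation}
The solution is unique if $\tan^2\varphi<\min\sigma/\max\sigma$, and these values of
$\varphi$ determine $\nu_\tau$.
\end{theorem}
Equation (\ref{nt}) is a scalar form of Eilenberger's equation, in a real version of the
Riccati coordinates of Schopohl and Maki~\cite{SM}. The theorem thus justifies the matrix
transport theory of the transmission eigenvalues for a slab.

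\subsubsection*{A slab of finite thickness: open channels}

The next result gives the order of the number of nearly perfect channels.
\begin{theorem}\label{thm-open}
There are constants $c,C>0$, which depend only on $\sigma$, such that
\begin{equation}\label{open}
\frac{c\,\tau}{(1+\tau)^2}\sqrt h\le\nu_\tau([1-h,1])\le\frac C\tau\sqrt h
\qquad\hbox{for all }\tau>0,\ 0<h\le\frac12 .
\end{equation}
In particular, for every $\tau>0$, the largest transmission eigenvalue $T_1$ converges to
$1$ in probability as $\eps\to0$.
\end{theorem}
There is no conflict with the kinetic theory: the waves that get through depend on the
realization of the medium.

\subsubsection*{A thick slab: universality}

Let $\chi$ be the continuous odd solution of $-\cL\chi=\mu$ on $\Sm$. It exists by the
Fredholm alternative, since the kernel of $\cL$ consists of the constants. Set
\begin{equation}\label{ell}
\ell=\frac{2\int_\Sm\mu\chi\,d\omega}{\int_\Sm|\mu|\,d\omega}>0.
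\end{equation}
In an isotropic medium, this is the transport mean free path, in the units of $L$,
multiplied by $\pi/2$ if $d=2$ and by $4/3$ if $d=3$.
\begin{theorem}\label{thm-bimodal}
For every $f\in C[0,1]$, we have
\begin{equation}\label{bimodal}
\lim_{\tau\to\infty}\frac\tau\ell\int Tf(T)\,\nu_\tau(dT)
=\int_0^1Tf(T)\,\frac{dT}{2T\sqrt{1-T}}.
\end{equation}
Consequently, with the inner limits taken in probability,
\begin{equation}\label{ohm}
\lim_{\tau\to\infty}\lim_{\eps\to0}\frac\tau N\sum_nT_n=\ell,\qquad
\lim_{\tau\to\infty}\lim_{\eps\to0}\frac{\sum_nT_n(1-T_n)}{\sum_nT_n}=\frac13 .
\end{equation}
\end{theorem}
The correlation function enters (\ref{bimodal}) only through the number $\ell$. The limit
$\eps\to0$ is taken first. A diagonal argument lets $\tau$ grow slowly as $\eps\to0$, but we
do not reach the whole range $1\ll\tau\ll N$ in which the law is expected. Nor do we treat
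the fluctuations of the conductance, or the non-integrable correlations of~\cite{CKR}.

Here is the plan. In Section~\ref{sec-formula} we express $\sum f_\varphi(T_n)$ through the
Green's function of a two-component equation. The doubling is Nazarov's idea~\cite{Nazarov}.
We show there that a weak absorption may be added at the cost of an error of a small rank,
so that no bound on the resolvent at a real energy is needed. Section~\ref{sec-finite}
contains the computation of the average Green's function and the proof of
Theorem~\ref{thm-limit}. Theorems~\ref{thm-open} and~\ref{thm-bimodal} are deduced in
Section~\ref{sec-thick} from an entropy inequality for (\ref{nt}). An auxiliary
concentration estimate is proved in Section~\ref{sec-aux}.

\section{A Green's function formula for the transmission eigenvalues}\label{sec-formula}

This section is deterministic: $q$ is any bounded real function supported in $D$. Inner
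products are antilinear in the first argument. For an operator $A$, we write
$\Re A=(A+A^*)/2$ and $\Im A=(A-A^*)/(2i)$. The trace of a $2\times2$ matrix is denoted by
$\tr$, and other traces by $\Tr$.

Let
\[
\sfn(\gamma)=\begin{pmatrix}\cos\gamma&\sin\gamma\\ \sin\gamma&-\cos\gamma\end{pmatrix},
\qquad e(\gamma)=\begin{pmatrix}\cos(\gamma/2)\\ \sin(\gamma/2)\end{pmatrix},
\qquad J=\sfn(0).
\]
The vectors $e(\gamma)$ and $e(\gamma+\pi)$ are orthonormal eigenvectors of $\sfn(\gamma)$,
with the eigenvalues $1$ and $-1$. Moreover, $\Re(J\sfn(\gamma))=\cos\gamma$. Fix
$\varphi\in(0,\pi/2)$, and put
\[
\varphi_0=\varphi,\quad\varphi_1=-\varphi,\qquad
\sfn_j=\sfn(\varphi_j),\quad e_j=e(\varphi_j),\quad e_j^\perp=e(\varphi_j+\pi).
\]
Let $\Theta(Z)$ be equal to $\sfn_0$ for $Z<0$, to $J$ for $0\le Z\le\tau$, and to $\sfn_1$
for $Z>\tau$. For $\eta>0$, we define on $L^2(\cC;\Cm^2)$
\begin{equation}\label{Geta}
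G_\eta=\big(P+q-i\eta\Theta(z/L)\big)^{-1},\qquad g=(P-i\eta)^{-1}.
\end{equation}

We will also use $G=(P+q-U)^{-1}$, where $U$ is any bounded operator with
$\Im(JU)\ge c_0>0$. In the case (\ref{Geta}), we may take $c_0=\eta\cos\varphi$. Since
$J(P+q)$ is self-adjoint, the inverse exists, $\|G\|\le1/c_0$, and
\begin{equation}\label{ward0}
c_0\|Gf\|_2^2\le\Im\langle f,JGf\rangle,\qquad c_0\|G^*f\|_2^2\le\Im\langle f,GJf\rangle.
\end{equation}
As $d\le3$, the operator $g$ is the convolution with an even function $g(x)\in L^2(\cC)$.
The identities
\begin{equation}\label{resolvent}
G=g+g(A+AGA)g,\quad A=U-q-i\eta,\qquad\Im g=\eta gg^*,
\end{equation}
show that $G-\Re g$ has a continuous kernel, and that $G(\cdot,x)$ and $G(x,\cdot)$ are in
$L^2$. Letting $f$ in (\ref{ward0}) tend to a point mass gives
\begin{equation}\label{ward}
\|G(\cdot,x)\|_2^2+\|G(x,\cdot)\|_2^2\le\frac{2\varrho(x)}{c_0},\qquad
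\varrho(x):=\Im\tr\big[J(G-\Re g)(x,x)\big].
\end{equation}
When $G=G_\eta$, we write $\varrho_\eta$ for $\varrho$.

Let $\Gamma_jw=(\sqrt{2\beta_k}\,w_k(z_j))_{|k|<1}$, and introduce the $N\times N$ matrix
\[
B[G]=e_1^T\,\Gamma_1G\,\Gamma_1^*\,e_1^\perp .
\]
\begin{prop}\label{prop-formula}
There is a constant $C$, which depends only on $\varphi$, such that for all
$0<\eta\le\eta'$,
\begin{equation}\label{formula}
\Big|\Tr B[G_\eta]-i\sum_{n=1}^Nf_\varphi(T_n)\Big|
\le C\Big[N\Big(\frac{\eta}{\eta'}\Big)^{1/4}
+\eta'\int_D\varrho_{\eta'}+\sqrt{\eta'}\int_{\partial D}\varrho_{\eta'}\Big].
\end{equation}
\end{prop}
We first obtain an exact identity at $\eta=0$, and then compare it with $\eta>0$.

\subsection{The problem without absorption}

For $\eta\ge0$, let $\beta_{k,\eta}$ be the square root of $1+i\eta-|k|^2$ in the closed
first quadrant. Suppose that $\eta>0$ and $w=G_\eta f$, with a source $f$ supported in $D$.
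On the side $j$ of the slab, the components of $w_k$ along $e_j$ and $e_j^\perp$ are
multiples of
\begin{equation}\label{leads}
e^{i\beta_{k,\eta}|z-z_j|}\quad\hbox{and}\quad e^{-i\bar\beta_{k,\eta}|z-z_j|},
\end{equation}
respectively. Hence, the restriction of $G_\eta$ to $D$ is the inverse of the following form
on $H^1(D;\Cm^2)$:
\begin{align*}
\cA_\eta[v,w]={}&\int_D\big(\nabla\bar v\cdot\nabla w+\bar v\cdot(q-1-i\eta J)w\big)\,dx\\
&+\sum_{j,k}\bar v_k(z_j)\cdot\big(\Im\beta_{k,\eta}-i\sfn_j\Re\beta_{k,\eta}\big)w_k(z_j).
\end{align*}
The form makes sense for $\eta=0$ as well. Its dissipation is
\begin{equation}\label{diss}
\cD_\eta[w]:=-\Im\cA_\eta[Jw,w]
=\eta\|w\|_{L^2(D)}^2+\cos\varphi\sum_{j,k}\Re\beta_{k,\eta}\,|w_k(z_j)|^2 .
\end{equation}

\begin{lemma}\label{lem-exact}
There is a linear map $f\mapsto w$ from $\Cm^N$ to $H^1(D;\Cm^2)$ such that
\begin{equation}\label{exact}
\cA_0w=\Gamma_1^*fe_1^\perp,\qquad e_1^T\Gamma_1w=if_\varphi(\ft\ft^*)f .
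\end{equation}
\end{lemma}
{\bf Proof.} Let both components of $w$ be bounded solutions of (\ref{helm}), chosen to
depend linearly on their incoming amplitudes. The amplitudes $a_j,b_j$ now belong to
$\Cm^N\otimes\Cm^2$, and $\Gamma_jw=a_j+b_j$. Integration by parts and (\ref{ampl}) give
\begin{equation}\label{sources}
\cA_0w=\Gamma_0^*F_0+\Gamma_1^*F_1,\qquad
F_j=\frac i2\big[(1-\sfn_j)b_j-(1+\sfn_j)a_j\big].
\end{equation}
If $F_0=F_1=0$, then $a_j+b_j=0$ by (\ref{diss}), and then $a_j=b_j=0$ by (\ref{sources}).
Therefore, the map $(a_0,a_1)\mapsto(F_0,F_1)$ is a bijection, and we may take $F_0=0$ and
$F_1=fe_1^\perp$. These conditions say that
\[
a_0=v_1e_0^\perp,\qquad b_0=v_2e_0,\qquad a_1=v_3e_1^\perp,\qquad b_1=v_4e_1-ife_1^\perp,
\]
for some $v_1,\dots,v_4\in\Cm^N$. In particular, $e_1^T\Gamma_1w=v_4$. By (\ref{smatrix})
and unitarity,
\[
b_1=\ft a_0+\fr'a_1,\qquad a_0=\fr^*b_0+\ft^*b_1 .
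\]
Take the $e_1$ component of the first equation and the $e_0^\perp$ component of the second.
The reflection matrices drop out. Since $e_0^\perp\cdot e_1=-\sin\varphi$ and
$e_0^\perp\cdot e_1^\perp=\cos\varphi$, we get
\[
v_4=-\sin\varphi\,\ft v_1,\qquad v_1=-\ft^*(\sin\varphi\,v_4+i\cos\varphi\,f).
\]
Eliminating $v_1$ gives $v_4=if_\varphi(\ft\ft^*)f$. $\Box$

\subsection{The proof of Proposition~\ref{prop-formula}}

The constants in this proof depend only on $\varphi$. Define the operator
\[
E_\eta v=\Big(\sqrt\eta\,v,\ \big(\sqrt{\eta/|\beta_{k,\eta}|}\,v_k(z_j)\big)_{j,k}\Big)
\]
from $H^1(D;\Cm^2)$ to $L^2(D;\Cm^2)\oplus\ell^2$. We have
\[
|\beta_{k,\eta}-\beta_{k,0}|=\frac{\eta}{|\beta_{k,\eta}+\beta_{k,0}|}
\le\frac{\eta}{|\beta_{k,\eta}|}\le\min\big(2\Re\beta_{k,\eta},\sqrt\eta\big),
\]
because $\eta=2\Re\beta_{k,\eta}\Im\beta_{k,\eta}$. Also, $\beta_k\le\Re\beta_{k,\eta}$ for
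$|k|<1$, and $|\beta_{k,\eta'}|^2\le(\eta'/\eta)|\beta_{k,\eta}|^2$. It follows that
\begin{gather}
\cA_\eta-\cA_0=E_\eta^*O_\eta E_\eta\quad\hbox{with }\|O_\eta\|\le1,\label{E1}\\
\|E_\eta v\|^2+|\Gamma_1v|^2\le C\cD_\eta[v],\qquad
\|E_\eta v\|\le(\eta/\eta')^{1/4}\|E_{\eta'}v\|.\label{E2}
\end{gather}

Let $w$ be as in Lemma~\ref{lem-exact}, and $w_\eta=\cA_\eta^{-1}\Gamma_1^*fe_1^\perp$, so
that $B[G_\eta]f=e_1^T\Gamma_1w_\eta$. From $\cD_\eta[w_\eta]\le|f|\,|\Gamma_1w_\eta|$ and
(\ref{E2}), we obtain
\begin{equation}\label{weta}
\|E_\eta w_\eta\|+|\Gamma_1w_\eta|\le C|f|.
\end{equation}
Thus, the matrix $B'=B[G_\eta]-if_\varphi(\ft\ft^*)$ has norm at most $C$. By (\ref{E1}),
\begin{equation}\label{wdiff}
w-w_\eta=\cA_\eta^{-1}E_\eta^*O_\eta E_\eta w .
\end{equation}
This implies $\cD_\eta[w-w_\eta]\le\|E_\eta(w-w_\eta)\|\,\|E_\eta w\|$, and (\ref{E2}) gives
\begin{equation}\label{Bdiff}
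|B'f|\le C\|E_\eta w\|\le C(\eta/\eta')^{1/4}\|E_{\eta'}w\|.
\end{equation}

The right side may be large for some $f$, as $w$ may excite a narrow resonance. We show that
this affects few dimensions. Let $X=E_{\eta'}\cA_{\eta'}^{-1}E_{\eta'}^*$. By (\ref{E2}),
\[
\|Xv\|^2\le C\cD_{\eta'}[\cA_{\eta'}^{-1}E_{\eta'}^*v]=C\Im\langle v,JXv\rangle .
\]
The operator $\Im(JG_{\eta'})$ is non-negative and has a continuous kernel. Its traces on
$L^2(D)$ and $L^2(\partial D)$ are therefore the integrals of $\varrho_{\eta'}$, and
\begin{equation}\label{HS}
\|X\|_{HS}^2\le C\Tr\Im(JX)\le C\eta'\int_D\varrho_{\eta'}
+C\sqrt{\eta'}\int_{\partial D}\varrho_{\eta'}.
\end{equation}
At most $4\|X\|_{HS}^2$ singular values of $X$ exceed $1/2$. Consider those $f$ for which
$O_{\eta'}E_{\eta'}w$ is orthogonal to the corresponding right singular vectors. They form a
subspace of codimension at most $4\|X\|_{HS}^2$. On this subspace, (\ref{weta}) and
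(\ref{wdiff}), used at $\eta'$, give
\[
\|E_{\eta'}w\|\le C|f|+\frac12\|E_{\eta'}w\|,
\]
so that $|B'f|\le C(\eta/\eta')^{1/4}|f|$ by (\ref{Bdiff}). On the orthogonal complement we
use $\|B'\|\le C$. Hence
\[
|\Tr B'|\le CN(\eta/\eta')^{1/4}+C\|X\|_{HS}^2,
\]
and (\ref{formula}) follows from (\ref{HS}). $\Box$

\section{The finite thickness regime}\label{sec-finite}

We now prove Theorem~\ref{thm-limit}. The potential is again $q=2\eps\one_DV$, and we take
the absorption $\eta=\kappa/L$, with $\kappa\in(0,1]$. It adds a term to (\ref{nt}):
\begin{equation}\label{ntk}
\mu\frac{\partial\alpha}{\partial Z}=\int_\Sm\sigma(\omega,\omega')\,
\frac{\sin\delta'+\sin(\theta'-\alpha)}{\cos\delta'}\,d\omega'-\kappa\sin\alpha .
\end{equation}

\begin{lemma}\label{lem-solve}
Problem \eqref{ntk}, \eqref{bc} has a solution for each $\kappa\in[0,1]$. Any sequence of
solutions with $\kappa\to0$ has a subsequence that converges pointwise to a solution of
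\eqref{nt}--\eqref{bc}. The latter is unique if $\tan^2\varphi<\min\sigma/\max\sigma$.
\end{lemma}
Most of the work goes into the following statement.
\begin{prop}\label{prop-main}
Fix $\kappa\in(0,1]$ and a solution of \eqref{ntk}, \eqref{bc}. Let $\cJ_\kappa$ be its
current \eqref{current} at $Z=\tau$. Then, with $\eta=\kappa/L$,
\begin{equation}\label{main}
\lim_{\eps\to0}\E\Big|\frac1N\Tr B[G_\eta]-i\cJ_\kappa\Big|=0,\qquad
\limsup_{\eps\to0}\,\sup_{x\in D}\E\varrho_\eta(x)\le\frac{C_d}{\cos\varphi},
\end{equation}
where $C_d$ depends only on the dimension.
\end{prop}
Let us first see how these two statements give the theorem.

\subsection*{Proof of Theorem~\ref{thm-limit}}

Apply Proposition~\ref{prop-formula} with $\eta=\kappa/L$ and $\eta'=\kappa^{1/5}/L$. We have
$\eta'|D|\le C\kappa^{1/5}\tau N$ and $\sqrt{\eta'}\,|\partial D|=o(N)$.
Proposition~\ref{prop-main}, used at $\kappa$ and at $\kappa^{1/5}$, yields
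\[
\limsup_{\eps\to0}\E\Big|\frac1N\sum_nf_\varphi(T_n)-\cJ_\kappa\Big|\le C\kappa^{1/5},
\]
with $C$ independent of $\kappa$. By Lemma~\ref{lem-solve}, along a sequence $\kappa\to0$
the numbers $\cJ_\kappa$ converge to the current $\cJ$ of a solution of
(\ref{nt})--(\ref{bc}). Hence $N^{-1}\sum f_\varphi(T_n)\to\cJ$ in $L^1(\mathbb P)$, for
each $\varphi\in(0,\pi/2)$.

A signed measure on $[0,1]$ that annihilates $f_\varphi$ for all small $\varphi$ annihilates
all the positive powers of $T$, as one sees by expanding in $\sin^2\varphi$. These functions
and the constants therefore span a dense subspace of $C[0,1]$. It follows that
$N^{-1}\sum f(T_n)$ has a deterministic limit for every continuous $f$. The limit is a
positive linear functional of $f$, which defines $\nu_\tau$, and it is determined by the
currents for small $\varphi$. $\Box$

\subsection*{The proof of Lemma~\ref{lem-solve}}

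The fraction in (\ref{ntk}) factors as
\begin{equation}\label{factor}
\frac{\sin\delta'+\sin(\theta'-\alpha)}{\cos\delta'}
=2\sin\frac{\alpha'-\alpha}2\,\cos\frac{\alpha-\check\alpha'}2\Big/\cos\frac{\alpha'-\check\alpha'}2,
\end{equation}
and both cosines on the right are at least $\cos\varphi$. Given a measurable $\tilde\alpha$
with $|\tilde\alpha|\le\varphi$, compute the primed quantities from $\tilde\alpha$. Then
solve (\ref{ntk}) as an ordinary differential equation for each $\omega$, starting from the
side where $\alpha$ is prescribed. By (\ref{factor}), the right side is non-positive at
$\alpha=\varphi$ and non-negative at $\alpha=-\varphi$, so $|\alpha|\le\varphi$.

The right side is also bounded, Lipschitz in $(\alpha,\alpha',\check\alpha',\kappa)$, and
uniformly continuous in $\omega$. By Gronwall's inequality, the map
$\tilde\alpha\mapsto\alpha$ is continuous in $L^1$, and its range is equicontinuous on each
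set $\{|\mu|\ge h\}$, $h>0$, uniformly in $\kappa$. The range is thus precompact in $L^1$.
The Schauder theorem gives a solution, and the Arzel\`a--Ascoli theorem gives the second
claim.

For the uniqueness, let $v$ be the difference of two solutions with $\kappa=0$. The
derivatives of (\ref{factor}) in $\alpha'$ and $\check\alpha'$ are
\[
\cos^2\frac{\alpha-\check\alpha'}2\Big/\cos^2\delta'\qquad\hbox{and}\qquad
-\sin^2\frac{\alpha-\alpha'}2\Big/\cos^2\delta',
\]
and the derivative in $\alpha$ is minus their sum. After the change $\omega'\to-\omega'$ in
the terms with the second of these, we obtain $\mu\partial_Zv=\int\tilde\sigma\,(v'-v)d\omega'$,
with zero incoming data. The kernel $\tilde\sigma(Z,\omega,\omega')$ is the average of
\[
\frac{\sigma(\omega,\omega')\cos^2\gamma-\sigma(\omega,-\omega')\sin^2\gamma}{\cos^2\delta'},
\qquad\gamma=\frac{\alpha-\check\alpha'}2\in[-\varphi,\varphi],
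\]
over the segment that joins the two solutions. By the assumption on $\varphi$, it lies
between two positive constants. Integration along a characteristic writes $v(Z,\omega)$ as
an integral of the means $\int\tilde\sigma v'd\omega'/\int\tilde\sigma d\omega'$ against a
positive weight of total mass at most $1-e^{-C\tau/|\mu|}$. Hence
$|v|\le(1-e^{-2C\tau})\|v\|_\infty$ for $|\mu|\ge1/2$. The means are then bounded by
$(1-c)\|v\|_\infty$ with some $c>0$, and so is $v$. Thus $v=0$. $\Box$

\subsection*{The effective medium}

Until the end of this section, $\tau$, $\varphi$, $\kappa$ and the solution $\alpha$ are
fixed, and the constants may depend on them. We use $\alpha$ to build a deterministic
operator $M$ that will approximate $\E G_\eta$. Set
\begin{equation}\label{Q}
Q(Z,\omega)=\frac1{\cos\delta}
\begin{pmatrix}\cos\theta&\sin\theta+\sin\delta\\ \sin\theta-\sin\delta&-\cos\theta\end{pmatrix}.
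\end{equation}
Since $|\theta|+|\delta|\le\varphi<\pi/2$, we have $|\sin\delta|\le\cos\theta$, that is,
$\Re(JQ)\ge0$. For any angle $\gamma$,
\begin{equation}\label{Qe}
Qe(\gamma)=\frac{\cos(\theta-\gamma)}{\cos\delta}\,e(\gamma)
+\frac{\sin(\theta-\gamma)-\sin\delta}{\cos\delta}\,e(\gamma+\pi).
\end{equation}
Thus $e(\check\alpha)$ and $e(\alpha+\pi)$ are eigenvectors of $Q$, with the eigenvalues $1$
and $-1$.

The lines spanned by these two vectors are transported by the linear system
\begin{equation}\label{lines}
2\mu\frac{dv}{dZ}=-Yv,\qquad
Y(Z,\omega)=\kappa J+\int_\Sm\sigma(\omega,\omega')Q(Z,\omega')\,d\omega'.
\end{equation}
Indeed, by (\ref{Qe}), the angle of a real solution $v=|v|e(\gamma)$ obeys
\[
\mu\frac{d\gamma}{dZ}=\int_\Sm\sigma(\omega,\omega')\,
\frac{\sin\delta'-\sin(\theta'-\gamma)}{\cos\delta'}\,d\omega'+\kappa\sin\gamma .
\]
For $\gamma=\alpha+\pi$, this is (\ref{ntk}). For $\gamma=\check\alpha$, it is (\ref{ntk})
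at $-\omega$, because $\sigma(-\omega,-\omega')=\sigma(\omega,\omega')$, while $\theta$ is
even and $\delta$ is odd. In other words, $Q$ solves Eilenberger's equation
$2\mu\partial_ZQ=[Q,Y]$.

Given a kernel $A(x,x')$, let $\cS[A]$ be the operator with the kernel
\[
\E[q(x)q(x')]\,A(x,x')=\frac4L\,\one_D(x)R_W(x-x')A(x,x')\one_D(x').
\]
The differences $y-y'$ are always taken in $[-W/2,W/2)^{d-1}$. By Schur's test,
\begin{equation}\label{schur}
\|\cS[A]\|\le\frac CL\sup_{D\times D}|A|.
\end{equation}
Define the bounded function
\[
K(Z,r)=\frac{i}{4(2\pi)^{d-1}}\int_\Sm e^{i\omega\cdot r}Q(Z,\omega)\,d\omega,
\]
which is continuous in $Z\in[0,\tau]$, uniformly in $r$. We also write $K$ for the kernel
$K(z'/L,x-x')$, and put
\begin{equation}\label{M}
\Sigma=\cS[\Re g+K],\qquad U_\lambda=i\eta\Theta(z/L)+(1-\lambda)\Sigma,\qquad M=(P-U_0)^{-1}.
\end{equation}

\begin{lemma}\label{lem-M}
For small $\eps$ and all $\lambda\in[0,1]$, the operator $U=U_\lambda$ satisfies
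\begin{equation}\label{adm}
\|U\|\le C/L,\qquad\Im(JU)\ge c/L .
\end{equation}
The kernel of $M-\Re g$ is bounded uniformly in $\eps$, and for each fixed $r_0$,
\begin{equation}\label{Mloc}
\sup\big\{|(M-\Re g-K)(x,x')|:\ x,x'\in D,\ |x-x'|\le r_0\big\}\to0 .
\end{equation}
Moreover,
\begin{equation}\label{Mcons}
L\|\cS[M]-\Sigma\|\to0,\qquad N^{-1}\Tr B[M]\to i\cJ_\kappa .
\end{equation}
\end{lemma}

\subsubsection*{The proof of Lemma~\ref{lem-M}: uniform bounds}

All the operators in (\ref{M}) commute with translations in $y$. A subscript $k$ denotes the
action on the mode $k$. In particular,
\[
g_k(z)=\frac{i}{2\beta_{k,\eta}}e^{i\beta_{k,\eta}|z|}.
\]
Since $W\ge L$, the quantity $|\beta_{k,\eta}|$ varies by a bounded factor over a cell of the
lattice of modes, so sums over $k$ may be estimated by integrals. The modes $|k|\le2$
contribute to $g(x)$ a function bounded by
$W^{1-d}\sum_{|k|\le2}|\beta_{k,\eta}|^{-1}\le C$. The other modes contribute a function of a
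bounded $L^2$ norm. Hence, the functions $R_W$ and $R_Wg$ are bounded in $L^1(\cC)$, and
their integrals over $\{|x|>r_0\}$ tend to zero as $r_0\to\infty$, uniformly in $\eps$. In
particular, $\|\Sigma\|\le C/L$.

For (\ref{adm}), it remains to show that $\Im(J\Sigma)\ge-o(1/L)$. The operator
$\cS[\Re g]$ is scalar and self-adjoint, and does not contribute. Let ${\cal K}_s$ be the
convolution with $4R_W(r)K(s/L,r)$, where $K$ is extended by its end values outside
$[0,\tau]$. Its symbol is
\begin{equation}\label{symbol}
\frac{i}{(2\pi)^{d-1}}\int_\Sm\hat R(p-\omega')Q(s/L,\omega')\,d\omega'+o(1),
\end{equation}
uniformly in $s$ and $p$. As $\hat R\ge0$ and $\Re(JQ)\ge0$, we have
$\Im(J{\cal K}_s)\ge-o(1)$. Take a real $\phi\in C_c^\infty(\Rm)$ with $\int\phi^2=1$, and let
$\phi_s(z)=L^{-1/4}\phi((z-s)/\sqrt L)$. By Schur's test and the continuity of $K$,
\[
\Big\|L\cS[K]-\one_D\int_\Rm\phi_s{\cal K}_s\phi_s\,ds\,\one_D\Big\|\to0,
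\]
and (\ref{adm}) follows.

Next, (\ref{resolvent}) with $q=0$ gives $M=g+g{\cal T}g$, with $\|{\cal T}\|\le C/L$.
Therefore,
\begin{equation}\label{dominate}
|(M_k-\Re g_k)(z,z')|\le C\eta\|g_k\|_2^2\le C\,\frac{\Re\beta_{k,\eta}}{|\beta_{k,\eta}|^2}.
\end{equation}
The kernel of $M-\Re g$ equals $W^{1-d}\sum_ke^{ik\cdot(y-y')}(M_k-\Re g_k)(z,z')$, and
(\ref{dominate}) shows that it is bounded. It also shows that, for small $h>0$, the modes
with $||k|-1|\le h$ contribute at most $C\sqrt h+o(1)$. The modes with $|k|\ge1+h$ contribute
$O(\eta)$, since for them the right side of (\ref{dominate}) is at most $C_h\eta|k|^{-3}$.

\subsubsection*{The proof of Lemma~\ref{lem-M}: the propagating modes}

Fix $h>0$. All estimates in this step are uniform in $|k|\le1-h$ and $Z'=z'/L\in[0,\tau]$.
The sums $\sum_\omega$ run over the two directions $\omega=(\pm\beta_k,k)$. We claim that,
for $|z-z'|\le r_0$,
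\begin{equation}\label{modes}
(M_k-\Re g_k)(z,z')=\frac{i}{4\beta_k}\sum_\omega e^{i\mu(z-z')}Q(Z',\omega)+o(1).
\end{equation}

Let $\rho_\omega$ be the Fourier transform of $4R_W\Re g$ at $\omega$. It is real and
bounded. Define $\sfu_\omega(Z)=\rho_\omega+iY(Z,\omega)$ for $Z\in[0,\tau]$, and
$\sfu_\omega(Z)=i\kappa\Theta(Z)$ otherwise. Let $\Phi_\omega(Z)$ solve
$2\mu\partial_Z\Phi_\omega=i\sfu_\omega\Phi_\omega$ with $\Phi_\omega(Z')=1$, and set
\[
F_\omega(Z)=\frac{i}{4|\mu|}\Phi_\omega(Z)\big[\sgn(\mu(Z-Z'))+Q(Z',\omega)\big].
\]
This function has the jump $i/(2\mu)$ at $Z'$, so that
\begin{equation}\label{Feq}
(-2i\mu\partial_Z-\sfu_\omega)F_\omega=\boldsymbol\delta_{Z'},
\end{equation}
where $\boldsymbol\delta$ is the Dirac mass.

We check that $F_\omega$ decays exponentially in both directions. Where $\mu(Z-Z')>0$, its
columns start on the line of $e(\check\alpha)$. They stay on that line up to the face of the
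slab, by (\ref{lines}), as the scalar $\rho_\omega$ changes only their phase. At the face,
the line is spanned by $e_j$, by (\ref{bc}). Beyond it, $2\mu\partial_ZF_\omega=-\kappa F_\omega$.
Where $\mu(Z-Z')<0$, the columns follow $e(\alpha+\pi)$ and arrive at $e_j^\perp$. Beyond
that face, $2\mu\partial_ZF_\omega=\kappa F_\omega$. In both cases $F_\omega$ decays away from
the slab.

Our approximation to $M_k(\cdot,z')$ is
\[
w(z)=\sum_\omega e^{i\mu(z-z')}F_\omega(z/L).
\]
Let $A=(U_0)_k-i\eta$. The functions $F_\omega$ are uniformly Lipschitz on each side of $Z'$.
The tail bounds on $R_W$ and $R_Wg$, together with (\ref{symbol}), give
\begin{equation}\label{Aw}
Aw(z)=\frac1L\sum_\omega e^{i\mu(z-z')}\big[(\sfu_\omega-i\kappa)F_\omega\big](z/L)+{\rm error}.
\end{equation}
The error is supported in $[0,\tau L]$ and is $O(1/L)$. It is $o(1/L)$ at distances greater
than $\sqrt L$ from the points $z_0$, $z_1$ and $z'$. Its $L^1$ norm is therefore $o(1)$.
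Further, $\beta_{k,\eta}=\beta_k+i\eta/(2\beta_k)+O(\eta^2)$, so that, uniformly in $z\neq0$,
\begin{equation}\label{gk}
g_k(z)=\sum_\omega e^{i\mu z}H_\omega(z/L)+o(1),\qquad
H_\omega(Z)=\frac{i}{2|\mu|}e^{-\kappa Z/(2\mu)}\one_{\{\mu Z>0\}}.
\end{equation}
Here $H_\omega$ is the decaying fundamental solution of $-2i\mu\partial_Z-i\kappa$. Hence,
(\ref{Feq}) means that
\begin{equation}\label{Fint}
F_\omega=H_\omega(\cdot-Z')+H_\omega*[(\sfu_\omega-i\kappa)F_\omega].
\end{equation}

Convolve (\ref{gk}) with (\ref{Aw}). The terms with equal directions are those in
(\ref{Fint}). The terms with different directions are integrals in $Z$ of
$e^{\pm2i\beta_kLZ}$ against functions that are bounded, exponentially decaying, and
equicontinuous apart from at most four jumps. Such functions form a precompact set in $L^1$,
so these terms tend to zero uniformly, by the Riemann--Lebesgue lemma. Thus, the residual
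\[
v=g_k(\cdot-z')+g_k*(Aw)-w
\]
tends to zero uniformly. As $|v(z)|\le Ce^{-c|z|/L}$, we also have $\|v\|_2=o(\sqrt L)$. The
exact kernel makes the residual vanish, and $(1-g_kA)^{-1}=1+M_kA$. Consequently,
\[
M_k(\cdot,z')-w=v+M_kAv .
\]
This tends to zero uniformly, since $\|A\|\le C/L$ and
$\|M_k\|_{L^2\to L^\infty}\le C\|g_k\|_2\le C\sqrt L$. If $|z-z'|\le r_0$, then
$\Phi_\omega(z/L)=1+o(1)$, and the two terms of $w$ that contain the sign function add up to
$-\sin(\beta_k|z-z'|)/(2\beta_k)+o(1)=\Re g_k(z-z')+o(1)$. This proves (\ref{modes}).

Now sum (\ref{modes}) over $k$, and let first $\eps\to0$ and then $h\to0$. Since
$d\omega=dk/\beta_k$ on each hemisphere, we obtain (\ref{Mloc}). The first limit in
(\ref{Mcons}) follows by Schur's test. For the second one, write
\[
\Tr B[M]=\sum_{|k|<1}2\beta_k\,e_1\cdot(M_k-\Re g_k)(z_1,z_1)e_1^\perp .
\]
At $Z=\tau$, the boundary condition gives $\theta+\varphi=\delta\sgn\mu$. By (\ref{Qe}),
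\[
e_1\cdot Q(\tau,\omega)e_1^\perp=\frac{\sin(\theta+\varphi)+\sin\delta}{\cos\delta}
=2\,\one_{\{\mu>0\}}\tan\delta .
\]
Hence, (\ref{dominate}) and (\ref{modes}) show that $N^{-1}\Tr B[M]$ converges to
\[
i\int_{\mu>0}\mu\tan\delta\,d\omega\Big/\int_{\mu>0}\mu\,d\omega .
\]
This equals $i\cJ_\kappa$, because $\mu\tan\delta$ is even in $\omega$. $\Box$

\subsection*{The proof of Proposition~\ref{prop-main}}

We trade the effective medium for the random one continuously. Let
\[
G^\lambda=(P+\sqrt\lambda\,q-U_\lambda)^{-1},\qquad0\le\lambda\le1,
\]
so that $G^0=M$ and $G^1=G_\eta$. This is the method of characteristics of random matrix
theory~\cite{Pastur,vSW}. The next estimate is proved in Section~\ref{sec-aux}.
\begin{prop}\label{prop-aux}
Let $U$ be a deterministic operator that satisfies \eqref{adm}, let $\lambda\in[0,1]$, and
$G=(P+\sqrt\lambda\,q-U)^{-1}$. Set
\[
\Xi_1=\sup_{x\in D}\big(\|G(\cdot,x)\|_2^2+\|G(x,\cdot)\|_2^2\big),\qquad
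\Xi_2=\sup_{x,x'\in D}|(G-\E G)(x,x')|.
\]
Then, for every $p<\infty$, uniformly in $\lambda$ and $U$,
\[
\|\Xi_1\|_{L^p(\mathbb P)}\le C_pL^{21/20},\qquad\|\Xi_2\|_{L^p(\mathbb P)}\le C_pL^{-1/6}.
\]
\end{prop}

Write the Karhunen--Lo\`eve expansion $q=\sum_n\zeta_nq_n$, with independent standard
Gaussian variables $\zeta_n$, so that $\cS[A]=\sum_nq_nAq_n$. Since
$\partial G^\lambda/\partial\zeta_n=-\sqrt\lambda\,G^\lambda q_nG^\lambda$, Gaussian
integration by parts gives
$\E[G^\lambda qG^\lambda]=-2\sqrt\lambda\,\E[G^\lambda\cS[G^\lambda]G^\lambda]$. Therefore,
\begin{equation}\label{flow}
\frac{d}{d\lambda}\E G^\lambda=\E\big[G^\lambda(\cS[G^\lambda]-\Sigma)G^\lambda\big].
\end{equation}
This identity holds for the kernels as well: by (\ref{resolvent}), $(G^\lambda-g)(x,x')$ is a
smooth function of $q$, with derivatives that grow polynomially in $\|q\|_\infty$.

Let
\[
\cE(\lambda)=\sup_{x,x'\in D}|(\E G^\lambda-M)(x,x')|.
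\]
It is continuous, and $\cE(0)=0$. By (\ref{schur}) and (\ref{Mcons}),
\begin{equation}\label{drift}
\|\cS[G^\lambda]-\Sigma\|\le\frac CL\big(\Xi_2+\cE(\lambda)+o(1)\big).
\end{equation}
The right side of (\ref{ward}) is linear in $G-\Re g$. Taking its expectation, and using the
boundedness of $M-\Re g$, we get
\begin{equation}\label{wardE}
\E\big(\|G^\lambda(\cdot,x)\|_2^2+\|G^\lambda(x,\cdot)\|_2^2\big)\le CL(1+\cE(\lambda)),
\qquad x\in D.
\end{equation}
We insert (\ref{drift}) in (\ref{flow}). The term with $\Xi_2$ is at most
$CL^{-1}\E[\Xi_1\Xi_2]\le CL^{1/20-1/6}$. For the other terms we use (\ref{wardE}), which
loses no power of $L$. The result is
\[
\cE(\lambda)\le o(1)+C\int_0^\lambda(1+\cE(s))(\cE(s)+o(1))\,ds .
\]
Gronwall's inequality, applied as long as $\cE\le1$, shows that
$\sup_\lambda\cE(\lambda)\to0$. Together with (\ref{Mloc}), this gives, uniformly in $x\in D$,
\[
\E\varrho_\eta(x)=\Im\tr[JK(z/L,0)]+o(1)
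=\frac{1}{2(2\pi)^{d-1}}\int_\Sm\frac{\cos\theta}{\cos\delta}\,d\omega+o(1).
\]
The second claim in (\ref{main}) follows.

We turn to the first claim. We have
\[
\|G^\lambda\Gamma_1^*\|_{HS}^2\le2\int_\Tm\|G^\lambda(\cdot,(z_1,y))\|_2^2\,dy,
\]
and a similar bound for $\Gamma_1G^\lambda$. The same use of (\ref{flow})--(\ref{wardE})
yields
\[
\Big|\frac d{d\lambda}\E\Tr B[G^\lambda]\Big|
\le\E\Big[\|\Gamma_1G^\lambda\|_{HS}\|\cS[G^\lambda]-\Sigma\|\,\|G^\lambda\Gamma_1^*\|_{HS}\Big]=o(N).
\]
Hence $N^{-1}\E\Tr B[G_\eta]\to i\cJ_\kappa$, by (\ref{Mcons}).

It remains to bound the variance. Let $F$ be a smooth functional of $q$, with the
differential $dF=\int_Db\,dq$. The Gaussian Poincar\'e inequality of Maurey and
Pisier~\cite{Pisier1} says that, for $2\le p<\infty$,
\begin{equation}\label{poincare}
\|F-\E F\|_{L^p(\mathbb P)}\le C_p\big\|[b]\big\|_{L^p(\mathbb P)},\qquad
[b]^2=\frac4L\int_D\int_DR_W(x-x')b(x)\bar b(x')\,dxdx'.
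\end{equation}
The function $R_W$ is bounded in $L^1\cap L^\infty$. By Young's inequality, the seminorm
$[b]$ satisfies
\begin{equation}\label{young}
[b]\le CL^{-1/2}\|b\|_{L^r(D)},\qquad1\le r\le2.
\end{equation}
For $F=\Tr B[G_\eta]$, we have $|b(x)|\le C|\Gamma_1G_\eta(\cdot,x)|\,|\Gamma_1G_\eta^*(\cdot,x)|$.
If $w$ is a column of $G_\eta(\cdot,x)$ or of $G_\eta^*(\cdot,x)$, with $x\in D$, then
$|w_k|$ decays at the rate $\Im\beta_{k,\eta}$ for $z>z_1$, by (\ref{leads}). This gives
$|\Gamma_1w|^2\le2\eta\|w\|_2^2$. Thus $|b|\le C\Xi_1/L$, and the variance of $F$ is at most
$CL^{-1}|D|L^{1/10}\le CNL^{1/10}$. This is $o(N^2)$, because $N\ge cL$. $\Box$

\section{The open channels and the thick slab regime}\label{sec-thick}

Theorems~\ref{thm-open} and~\ref{thm-bimodal} both come from the following estimates. For
the open channels, it is essential that (\ref{twosided}) is uniform as $\varphi\to\pi/2$.
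\begin{prop}\label{prop-current}
The current of any solution of \eqref{nt}--\eqref{bc} is independent of $Z$, and
\begin{equation}\label{twosided}
\frac{c\,\varphi}{1+\tau}\le\cJ\le\frac{C\varphi}{\tau},
\end{equation}
where $c,C>0$ depend only on $\sigma$. Moreover, with $C_\varphi$ independent of $\tau$,
\begin{equation}\label{asympt}
\Big|\cJ-\frac{\ell\varphi}{\tau}\Big|\le\frac{C_\varphi}{\tau^2}.
\end{equation}
\end{prop}

\subsubsection*{An entropy inequality}

We abbreviate $\sfs=\sin\delta$, $\sfc=\cos\delta$ and $\gamma=\theta'-\theta$. Adding and
subtracting the equations (\ref{nt}) at $\omega$ and at $-\omega$, we get
\begin{align}
\mu\frac{\partial}{\partial Z}\tan\delta&=\int_\Sm\sigma\,\frac{\sin\gamma}{\sfc\sfc'}\,d\omega',\label{eq-delta}\\
\mu\frac{\partial\theta}{\partial Z}&=\int_\Sm\sigma\,\frac{\sfs'-\sfs\cos\gamma}{\sfc'}\,d\omega'.\label{eq-theta}
\end{align}
The integrand in (\ref{eq-delta}) is antisymmetric in $(\omega,\omega')$. Hence
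$I=\int\mu\tan\delta\,d\omega$, and with it $\cJ$, does not depend on $Z$. By (\ref{bc}) and
the bound $|\alpha|\le\varphi$, we have $\mu\delta\ge0$ at both faces, and
\begin{equation}\label{faces}
\theta=\varphi-|\delta|\ \hbox{ at }Z=0,\qquad\theta=-\varphi+|\delta|\ \hbox{ at }Z=\tau,
\qquad\int_\Sm|\mu\delta|\,d\omega\le I\ \hbox{ at }Z=0,\tau .
\end{equation}

Multiply (\ref{eq-delta}) by $\theta$ and (\ref{eq-theta}) by $\tan\delta$. Add the results,
integrate in $\omega$, and symmetrize:
\begin{equation}\label{entropy}
-\frac{d}{dZ}\int_\Sm\mu\theta\tan\delta\,d\omega
=\frac12\iint\frac{\sigma}{\sfc\sfc'}
\Big[(\sfs-\sfs')^2+\gamma\sin\gamma-(1-\cos\gamma)(\sfs^2+\sfs'^2)\Big]d\omega\,d\omega'.
\end{equation}
The negative term is controlled by the constraint $|\theta|+|\delta|\le\varphi$. It gives
$|\sfs|\le\min(\sin\varphi,\cos\theta)$, so that
\[
\sfs^2+\sfs'^2\le\sin\varphi\,(\cos\theta+\cos\theta')\le2\sin\varphi\cos\frac\gamma2 .
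\]
Since $|\gamma|\le2\varphi<\pi$, it follows that
\[
(1-\cos\gamma)(\sfs^2+\sfs'^2)\le2\sin\varphi\,\sin\frac\gamma2\,\sin\gamma
\le\sin\varphi\,\gamma\sin\gamma .
\]
At each face, $|\int\mu\theta\tan\delta\,d\omega|\le\varphi I$. Integrating (\ref{entropy}),
we arrive at
\begin{equation}\label{H}
\int_0^\tau\!\!\iint\frac{(\sfs-\sfs')^2+(1-\sin\varphi)\gamma\sin\gamma}{\sfc\sfc'}
\,d\omega\,d\omega'dZ\le\frac{4\varphi I}{\min\sigma}.
\end{equation}

\subsubsection*{The proof of Proposition~\ref{prop-current}}

Let $a(Z)=\int|\tan\delta|\,d\omega$. Since $\sfs/\sfc$ is odd, the Cauchy--Schwarz
inequality gives
\[
a^2\le\int\frac{\sfs^2}{\sfc}\,d\omega\int\frac{d\omega}{\sfc}
=\frac12\iint\frac{(\sfs-\sfs')^2}{\sfc\sfc'}\,d\omega\,d\omega'.
\]
Thus $\int_0^\tau a^2dZ\le C\varphi I$, by (\ref{H}). As $0\le I\le a(Z)$ for each $Z$, we
obtain $I\le C\varphi/\tau$.

For the lower bound, use $1/\sfc'\le1+|\tan\delta'|$ in (\ref{eq-theta}). It gives
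$|\mu\partial_Z\theta|\le C(a+|\sfs|)$, and then $\int|\mu\partial_Z\theta|\,d\omega\le Ca$.
By (\ref{faces}),
\[
2\varphi\int_\Sm|\mu|\,d\omega-2I\le\int_\Sm|\mu|\big(\theta(0,\omega)-\theta(\tau,\omega)\big)d\omega
\le C\int_0^\tau a\,dZ\le C\sqrt{\tau\varphi I}.
\]
Hence $I\ge c\varphi/(1+\tau)$, and (\ref{twosided}) is proved.

Now let the constants depend on $\varphi$. Write (\ref{eq-theta}) as
\[
\mu\frac{\partial\theta}{\partial Z}=\cL(\tan\delta)+{\cal R},\qquad
{\cal R}=\sfs\int_\Sm\sigma\Big(\frac1\sfc-\frac{\cos\gamma}{\sfc'}\Big)d\omega'.
\]
We have $|{\cal R}|\le C\int(\sfs^2+\sfs'^2+\gamma^2)\,d\omega'$. As $\sfs$ is odd and
$\gamma^2\le C\gamma\sin\gamma$, inequality (\ref{H}) shows that
$\int_0^\tau\int|{\cal R}|\,d\omega dZ\le CI\le C/\tau$. Multiply the equation by $\chi$ and
integrate in $\omega$ and $Z$. The operator $\cL$ is symmetric, so
$\int\chi\,\cL(\tan\delta)\,d\omega=-I$. Using (\ref{faces}) once more, we find
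\[
\tau I=\int_\Sm\mu\chi\big(\theta(0,\omega)-\theta(\tau,\omega)\big)d\omega+O(1/\tau)
=2\varphi\int_\Sm\mu\chi\,d\omega+O(1/\tau).
\]
In view of (\ref{ell}), this is (\ref{asympt}). $\Box$

\subsection*{Proof of Theorem~\ref{thm-open}}

Let $\Pi$ be the image of the measure $T\nu_\tau(dT)$ under the map $s=\sqrt{1-T}$. With
$\xi=\cot\varphi$, identity (\ref{transform}) becomes the Poisson integral
\begin{equation}\label{poisson}
\cJ=\int\frac{\xi}{\xi^2+s^2}\,\Pi(ds).
\end{equation}
By (\ref{twosided}), it is at most $A_2=C/\tau$ for all $\xi>0$, and at least
$A_1=c/(1+\tau)$ for $\xi\le1$. The first bound gives
\begin{equation}\label{upper}
\Pi([0,\xi])\le2A_2\xi,\qquad\xi>0.
\end{equation}
For $0<r\le1$, it follows that
\[
\int_{s>r}\frac{\Pi(ds)}{s^2}\le\int_r^\infty\frac{2\Pi([0,s])}{s^3}\,ds\le\frac{4A_2}{r}.
\]
The second bound then gives $A_1\le\Pi([0,r])/\xi+4A_2\xi/r$. The choice $\xi=rA_1/(8A_2)$
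yields
\begin{equation}\label{lower}
\Pi([0,r])\ge\frac{A_1^2}{16A_2}\,r .
\end{equation}
For $h\le1/2$, we have $\Pi([0,\sqrt h])\le\nu_\tau([1-h,1])\le2\Pi([0,\sqrt h])$. Thus,
(\ref{upper}) and (\ref{lower}) imply (\ref{open}).

Finally, apply (\ref{limit}) to a continuous $f\ge0$ that equals one on $[1-h,1]$ and
vanishes below $1-2h$. Its integral is positive, so $\mathbb P(T_1\ge1-2h)\to1$. $\Box$

\subsection*{Proof of Theorem~\ref{thm-bimodal}}

By (\ref{upper}), the measures $(\tau/\ell)\Pi$ on $[0,1]$ have bounded mass. By
(\ref{asympt}) and (\ref{poisson}), any of their weak limit points $\Pi_\infty$, as
$\tau\to\infty$, satisfies
\[
\int\frac{\xi}{\xi^2+s^2}\,\Pi_\infty(ds)=\varphi=\arctan\frac1\xi
=\int_0^1\frac{\xi\,ds}{\xi^2+s^2},\qquad\xi>0.
\]
Expanding at large $\xi$, we see that $\Pi_\infty$ and the Lebesgue measure on $[0,1]$ have
the same even moments, and hence coincide. The change of variables $T=1-s^2$ gives
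(\ref{bimodal}). The limits (\ref{ohm}) follow from (\ref{limit}) and (\ref{bimodal}), with
$f=1$ and $f=1-T$ in the latter, as $\int_0^1s^2ds=1/3$. $\Box$

\section{Proof of Proposition~\ref{prop-aux}}\label{sec-aux}

We follow the strategy of Black, Drogin and Hern\'andez~\cite{BDH}, which builds
on~\cite{Bourgain,SSW}. At a slightly larger absorption, the potential is a small
perturbation. The columns of $G$ are therefore concentrated near the unit sphere in
frequency, and the curvature of the sphere makes them spread out in space.

Let $\eta_1=L^{-99/100}$, $\Lambda=|P-i\eta_1|^{-1}$ and $\|w\|_\pm=\|\Lambda^{\mp1/2}w\|_2$.
Then
\begin{equation}\label{embed}
\|w\|_2\le\eta_1^{-1/2}\|w\|_+,\qquad\|w\|_-\le\eta_1^{-1/2}\|w\|_2.
\end{equation}
We write $\int d\xi$ for $W^{1-d}\sum_k\int d\xi_1/(2\pi)$, with $\xi=(\xi_1,k)$. Since
$W\ge L$, the symbol $\Lambda(\xi)$ varies by a bounded factor over a cell of the lattice.
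As $d\le3$, this gives
\begin{equation}\label{Lambda}
\int_{|\xi|\le2}\Lambda\,d\xi\le C\log L,\qquad\int_{|\xi|>2}\Lambda^2\,d\xi\le C.
\end{equation}

We will need the estimate
\begin{equation}\label{L4}
\|w\|_4\le CL^{1/8}\|w\|_+ .
\end{equation}
For $d=2,3$, the Stein--Tomas theorem~\cite[Chapter IX]{Stein} states that the extension
operator $f\mapsto\int_\Sm e^{i\omega\cdot x}f(\omega)d\omega$ is bounded from $L^2(\Sm)$ to
$L^6(\Rm^d)$. Apply it on each sphere of a radius between $1/2$ and $2$, and use the
Cauchy--Schwarz inequality in the radius. For the other frequencies, use the Sobolev
embedding. This gives $\|w\|_6\le C\sqrt{\log L}\,\|w\|_+$ on $\Rm^d$.

To transfer this bound to $\cC$, extend $w$ periodically and multiply it by $\phi(y/W)$,
where $|\phi|\ge1$ on $[-1/2,1/2]^{d-1}$, and $\hat\phi$ is smooth and supported in the unit
ball. Different modes are then spread over disjoint sets of frequencies of the width $2/W$,
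so the norm $\|\cdot\|_+$ increases at most by a constant factor. Now (\ref{L4}) follows
from $\|w\|_4\le\|w\|_2^{1/4}\|w\|_6^{3/4}$ and (\ref{embed}).

Next, we estimate the self-adjoint operator $\Lambda^{1/2}q\Lambda^{1/2}=\sum_n\zeta_nA_n$,
where $A_n=\Lambda^{1/2}q_n\Lambda^{1/2}$. The noncommutative Khintchine
inequality~\cite[Section 9.8]{Pisier2} says that
\[
\E\Tr\Big(\sum_n\zeta_nA_n\Big)^{2j}\le C_j\Tr\Big(\sum_nA_n^2\Big)^j,\qquad j=1,2,\dots
\]
Here $\sum A_n^2=\Lambda^{1/2}\cS[\Lambda]\Lambda^{1/2}$. The operator $\cS[\Lambda]$ is the
compression to $D$ of the Fourier multiplier $4L^{-1}\hat R*\Lambda$. By (\ref{assume}) and
(\ref{Lambda}), we have $0\le\cS[\Lambda]\le CL^{-1}\log L\,\one_D$. Also,
$\|\Lambda\|\le1/\eta_1$ and $\|\one_D\Lambda\|_{HS}^2\le C|D|/\eta_1^2$. Hence, for $j\ge2$,
\[
\E\|\Lambda^{1/2}q\Lambda^{1/2}\|^{2j}\le C_j|D|\big(L^{-1/100}\log L\big)^j .
\]
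The volume $|D|$ is polynomial in $L$, by (\ref{width}). Assumption (\ref{assume}) gives
$\E|V(x)-V(x')|^2\le C|x-x'|$. By the Dudley and Borell inequalities, $\sup_D|V|$ has mean
$O(\sqrt{\log L})$ and Gaussian tails. It follows that the event
\[
\Omega_L=\big\{\|\Lambda^{1/2}q\Lambda^{1/2}\|\le1/2,\ \|q\|_\infty\le\sqrt{\eta_1}\big\}
\]
has probability $1-O(L^{-j})$ for every $j$.

We work on $\Omega_L$. The operator $\Lambda^{1/2}(P-i\eta_1)\Lambda^{1/2}$ is unitary, so
$G'=(P+\sqrt\lambda\,q-i\eta_1)^{-1}$ satisfies $\|G'f\|_+\le2\|f\|_-$. Split
$(P-i\eta_1)^{-1}\boldsymbol\delta_x=u_x+v_x$ into the frequencies $|\xi|\le2$ and
$|\xi|>2$. By (\ref{Lambda}), we have $\|u_x\|_+\le C\sqrt{\log L}$ and $\|v_x\|_2\le C$.
Therefore, $\|q(u_x+v_x)\|_-\le C\sqrt{\log L}$. The resolvent identity gives
\[
\|G'(\cdot,x)-v_x\|_+\le C\sqrt{\log L},\qquad\|G'(\cdot,x)\|_2\le C\sqrt{\log L/\eta_1}.
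\]
As in (\ref{resolvent}), we have $G=G'+G'(A+AGA)G'$, now with $A=U-i\eta_1$. By (\ref{adm}),
$\|A+AGA\|\le CL\eta_1^2$. Together with (\ref{embed}), this yields
\begin{equation}\label{columns}
\|G(\cdot,x)-v_x\|_+\le CL\eta_1\sqrt{\log L}\le CL^{1/50},
\end{equation}
for all $x$. The rows $G(x,\cdot)$ obey the same bound, since the kernel of $G'$ is
symmetric. In particular, $\Xi_1\le CL^{26/25}$ on $\Omega_L$. Outside of this event, the
resolvent identity still gives
\begin{equation}\label{crude}
\Xi_1\le CL^4(1+\|q\|_\infty)^2 .
\end{equation}
This proves the estimate for $\Xi_1$.

The differential of $(G-g)(x,x')$ with respect to $q$ is given by
$b=-\sqrt\lambda\,G(x,\cdot)G(\cdot,x')$. On $\Omega_L$, by (\ref{L4}) and (\ref{columns}),
each factor is the sum of a function of a bounded $L^2$ norm and a function whose $L^4$ norm
is at most $CL^{1/8+1/50}$. Using (\ref{young}) with $r=1$, $4/3$ and $2$, we get
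\[
[b]\le CL^{-1/2+1/4+1/25}\le CL^{-1/5}.
\]
Outside of $\Omega_L$, we use (\ref{crude}) and (\ref{young}) with $r=1$. Inequality
(\ref{poincare}) now gives
\[
\|(G-\E G)(x,x')\|_{L^p(\mathbb P)}\le C_pL^{-1/5}
\]
for all $p<\infty$, uniformly in $x$ and $x'$.

It remains to take the supremum. For $|r|\le1$, Plancherel's identity gives
$\|g(\cdot+r)-g\|_2\le CL|r|^{1/2}$. By (\ref{resolvent}), the kernel of $G-g$ is H\"older
continuous of the order $1/2$, with a constant at most $CL^3(1+\|q\|_\infty)^2$. We may thus
replace $D\times D$ by a grid of the spacing $L^{-8}$, at the cost $O(1/L)$ in
$L^p(\mathbb P)$. The grid has at most $L^C$ points, so
$\|\Xi_2\|_{L^p(\mathbb P)}\le C_pL^{C/p-1/5}$. This is at most $C_pL^{-1/6}$ for large $p$,
and the bound for smaller $p$ follows. $\Box$

\begin{thebibliography}{99}

\bibitem{BBDR} S. Bachmann, M. Butz and W. De Roeck, Disordered quantum wires: microscopic
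origins of the DMPK theory and Ohm's law, J. Stat. Phys. {\bf 148} (2012), 164--189.

\bibitem{BDR} S. Bachmann and W. De Roeck, From the Anderson model on a strip to the DMPK
equation and random matrix theory, J. Stat. Phys. {\bf 139} (2010), 541--564.

\bibitem{Beenakker} C. W. J. Beenakker, Random-matrix theory of quantum transport,
Rev. Mod. Phys. {\bf 69} (1997), 731--808.

\bibitem{BB} C. W. J. Beenakker and M. B\"uttiker, Suppression of shot noise in metallic
diffusive conductors, Phys. Rev. B {\bf 46} (1992), 1889--1892.

\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, Self-consistent equations and quantum
diffusion for the Anderson model, arXiv:2506.06468.

\bibitem{Bourgain} J. Bourgain, On random Schr\"odinger operators on $\mathbb Z^2$,
Discrete Contin. Dyn. Syst. {\bf 8} (2002), 1--15.

\bibitem{CKR} T. Chen, T. Komorowski and L. Ryzhik, The weak coupling limit for the random
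Schr\"odinger equation: The average wave function, arXiv:1609.02623.

\bibitem{Dorokhov} O. N. Dorokhov, On the coexistence of localized and extended electronic
states in the metallic phase, Solid State Commun. {\bf 51} (1984), 381--384.

\bibitem{Eilenberger} G. Eilenberger, Transformation of Gorkov's equation for type II
superconductors into transport-like equations, Z. Phys. {\bf 214} (1968), 195--213.

\bibitem{ESY} L. Erd\H os, M. Salmhofer and H.-T. Yau, Quantum diffusion of the random
Schr\"odinger evolution in the scaling limit, Acta Math. {\bf 200} (2008), 211--277.

\bibitem{EY} L. Erd\H os and H.-T. Yau, Linear Boltzmann equation as the weak coupling limit
of a random Schr\"odinger equation, Comm. Pure Appl. Math. {\bf 53} (2000), 667--735.

\bibitem{GG} D. Gaspard and A. Goetschy, How shaped waves propagate in scattering media,
arXiv:2609.39586.

\bibitem{Hernandez} F. Hern\'andez, Quantum diffusion via an approximate semigroup property,
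arXiv:2206.12998.

\bibitem{MPK} P. A. Mello, P. Pereyra and N. Kumar, Macroscopic approach to multichannel
disordered conductors, Ann. Physics {\bf 181} (1988), 290--317.

\bibitem{Nazarov} Yu. V. Nazarov, Limits of universality in disordered conductors,
Phys. Rev. Lett. {\bf 73} (1994), 134--137.

\bibitem{OpenAI} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in
dimensions at least three, preprint, 2026, github.com/openai/math.

\bibitem{Pastur} L. A. Pastur, On the spectrum of random matrices, Theoret. Math. Phys.
{\bf 10} (1972), 67--74.

\bibitem{Pisier1} G. Pisier, Probabilistic methods in the geometry of Banach spaces, in
Lecture Notes in Math. {\bf 1206}, Springer, 1986, 167--241.

\bibitem{Pisier2} G. Pisier, Introduction to Operator Space Theory, Cambridge University
Press, 2003.

\bibitem{SSW} W. Schlag, C. Shubin and T. Wolff, Frequency concentration and localization
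lengths for the Anderson model at small disorders, J. Anal. Math. {\bf 88} (2002), 173--220.

\bibitem{SM} N. Schopohl and K. Maki, Quasiparticle spectrum around a vortex line in a
$d$-wave superconductor, Phys. Rev. B {\bf 52} (1995), 490--493.

\bibitem{vSW} P. von Soosten and S. Warzel, Random characteristics for Wigner matrices,
Electron. Commun. Probab. {\bf 24} (2019).

\bibitem{Spohn} H. Spohn, Derivation of the transport equation for electrons moving through
random impurities, J. Stat. Phys. {\bf 17} (1977), 385--412.

\bibitem{Stein} E. M. Stein, Harmonic Analysis, Princeton University Press, 1993.

\bibitem{VV} B. Valk\'o and B. Vir\'ag, Random Schr\"odinger operators on long boxes, noise
explosion and the GOE, Trans. Amer. Math. Soc. {\bf 366} (2014), 3709--3728.

\bibitem{VM} I. M. Vellekoop and A. P. Mosk, Universal optimal transmission of light through
disordered materials, Phys. Rev. Lett. {\bf 101} (2008), 120601.

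\end{thebibliography}

\end{document}
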